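\documentclass{amsart}
\usepackage{amssymb}

\title[The genera of supersingular curves]
{The genera of supersingular curves in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\bF{\mathbf F}
\newcommand\bQ{\mathbf Q}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\cM{\mathcal M}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\fS{\mathfrak S}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\begin{document}

\begin{abstract}
We prove that almost every positive integer is the genus of a smooth supersingular curve over $\bF_p$ if $p\equiv 3\pmod 4$ and $p>3$. For $p\equiv 1\pmod 4$ the genera have lower density at least $1-1/(2p)$, and for $p=3$ at least $1/3$.
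\end{abstract}

\maketitle

\section{Introduction}
This note concerns the genera of supersingular curves in a fixed characteristic $p$. Curves are smooth, projective and geometrically connected. A curve over a finite field with $Q$ elements is supersingular if each of its Frobenius eigenvalues is $\sqrt Q$ times a root of unity.

It is a well-known open question whether there is a supersingular curve of every genus in every characteristic, see~\cite{Pries}. A positive answer would follow from a conjecture of Oort~\cite[8.5.7]{Oort}, although a dimension count gives no reason to expect such curves in large genus. For $p=2$, van der Geer and van der Vlugt~\cite{GV} constructed them in every genus. For odd $p$, they exist in genus at most $4$, see~\cite{KHS}, and in special families of unbounded genus. These families consist of fibre products of Artin--Schreier curves, whose genera have restricted expansions in base $p$~\cite{KP}, and of quotients of Hermitian and Fermat curves (\cite{GSX} and~\cite{Aoki}). To our knowledge, there is no odd $p$ for which the set of genera was known to have positive upper density.

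We begin with the curves that we use.

\begin{prop}\label{curve}
Let $d>1$ be an odd divisor of $p^u+1$ for some $u\geq 1$. Let $q$ be a power of $p$ such that $q-1$ is prime to $d$, and let $e$ be a positive divisor of $q-1$. Then the smooth projective model of
\[
y^{de}=x(1-x)^{q-1}
\]
is a supersingular curve over $\bF_p$ of genus $e(d-1)/2$.
\end{prop}

We do not claim that these curves are new. They are cyclic quotients of Fermat curves of a type studied by Aoki~\cite{Aoki}. What matters for us is that $e$ need not divide any number $p^u+1$, and is subject only to a mild condition relative to $d$.

From now on $p$ is odd. We call a positive integer $g$ \emph{admissible} unless
\begin{itemize}
\item $p\equiv 1\pmod 4$ and $g$ is an odd multiple of $p$, or
\item $p=3$ and $g$ is prime to $3$.
\end{itemize}
Our main result is the following.

\begin{thm}\label{main}
There is a constant $c=c(p)>0$ such that all but $O(X/(\log X)^c)$ of the admissible integers $g\leq X$ are genera of supersingular curves over $\bF_p$.

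In particular, the set of genera of supersingular curves over $\bF_p$ has density one if $p\equiv 3\pmod 4$ and $p>3$. Its lower density is at least $1-1/(2p)$ if $p\equiv 1\pmod 4$, and at least $1/3$ if $p=3$.
\end{thm}

Theorem~\ref{main} does not settle the question for every genus. It leaves an exceptional set of density zero, and it says nothing about inadmissible $g$, see Remark~\ref{limits}.

Most of the work goes into a statement about divisors.

\begin{prop}\label{divisor}
There is a constant $c=c(p)>0$ with the following property. For all but $O(X/(\log X)^c)$ admissible integers $g\leq X$, one can write
\[
2g=e(d-1),
\]
where $e$ is prime to $p$, and every prime factor of $d$ exceeds $\exp((\log X)^{0.001})$ and divides $p^u+1$ for some odd $u$.
\end{prop}

Here is why one may expect this. At least $5/16$ of all primes divide $p^u+1$ for some odd $u$. So the proportion of integers up to $X$ that are allowed as $d$ is at least about $(\log X)^{-11/16}$. A typical $g\leq X$ has about $(\log X)^{\log 2}$ divisors, and
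\[
\log 2=0.6931\ldots>0.6875=11/16.
\]
The threshold $\log 2$ goes back to Erd\H{o}s's work on divisors in residue classes~\cite{Erdos}. Revealing the prime factors of an integer in stages, so as to repeat a trial with positive probability of success, is a method we take from Maier and Tenenbaum~\cite{MT}, see also~\cite{HT}.

Section~\ref{pre} collects the tools. Proposition~\ref{curve} is proved in Section~\ref{proof of curve}, Proposition~\ref{divisor} in Section~\ref{proof of divisor}, and Theorem~\ref{main} in Section~\ref{proof of main}.

\subsection*{Notation}
The letters $\ell$, $r$, $t$ denote primes. We write $\varphi$ for Euler's function, $\tau(n)$ for the number of divisors of $n$, $\omega(n)$ for the number of its prime factors, and $\ord_n(p)$ for the order of $p$ modulo $n$. Implied constants may depend on $p$, and on nothing else unless indicated.

\section{Preliminaries}\label{pre}
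We first recall four standard results.

\begin{thm}[{Upper bound sieve, \cite[Theorem 2.2]{HR}}]\label{upper sieve}
Let $Y\geq 2$. For each prime $5\leq r\leq Y$, let $\Omega_r$ be a set of at most three residue classes modulo $r$. The number of integers in $(Y,2Y]$ that lie in none of these classes is $\ll Y\prod_r(1-|\Omega_r|/r)$.
\end{thm}

\begin{thm}[{Fundamental lemma, \cite[Lemma 6.3]{IK}}]\label{lower sieve}
There is an absolute constant $s_0$ with the following property. Let $\cP$ be a set of odd primes not exceeding $Z\geq 2$, let $H\geq 0$, and let $\gamma$ be a multiplicative function with $0\leq\gamma(r)\leq 1/(r-1)$ for $r\in\cP$. Consider a finite sequence of integers. For a squarefree product $s$ of primes in $\cP$, write the number of terms divisible by $s$ as $\gamma(s)H+R_s$. If $D\geq Z^{s_0}$, the number of terms with no prime factor in $\cP$ is at least
\[
\frac12H\prod_{r\in\cP}(1-\gamma(r))-\sum_{s\leq D}|R_s|.
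\]
\end{thm}

Put $\Delta(x)=\int_x^{2x}d\xi/\log\xi$ and
\[
E(x;n)=\max_{(k,n)=1}\Bigl|\#\{\ell\in(x,2x]:\ell\equiv k \bmod n\}-\frac{\Delta(x)}{\varphi(n)}\Bigr|.
\]

\begin{thm}[{\cite[Corollary 5.29 and Theorem 17.1]{IK}}]\label{primes}
Let $A>0$ and $x\geq 2$.
\begin{enumerate}
\item \textnormal{(Siegel--Walfisz)} If $\psi$ is a nonprincipal Dirichlet character of modulus at most $(\log x)^A$, then $\sum_{r\leq x}\psi(r)\ll_A x/(\log x)^2$.
\item \textnormal{(Bombieri--Vinogradov)} We have $\sum_{n\leq x^{1/3}}\tau(n)E(x;n)\ll_A x/(\log x)^A$.
\end{enumerate}
\end{thm}

The second part is usually stated without $\tau(n)$. This weight can be inserted by the Cauchy--Schwarz inequality and the trivial bound $E(x;n)\ll x/\varphi(n)$.

\begin{thm}[Kubilius model, \cite{Tenenbaum}]\label{model}
Let $\xi_r$, for $r$ prime, be independent random variables with values in $\{0,1\}$, where $\xi_r=1$ has probability $1/r$. Let $2\leq Z\leq N$ and $U=\log N/\log Z$, and choose a positive integer $n\leq N$ uniformly at random. The total variation distance between the distributions of $(1_{r\mid n})_{r\leq Z}$ and $(\xi_r)_{r\leq Z}$ is $O(U^{-U}+N^{-1/2})$.
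\end{thm}

Next, we describe the primes from which $d$ will be built.

\begin{defn}
An odd prime $\ell$ is \emph{good} if $p^u\equiv-1\pmod\ell$ for some odd $u\geq 1$.
\end{defn}

Let $\varepsilon$ be the Dirichlet character modulo $4p$ given on odd positive $n$ by the Jacobi symbol $\left(\frac{-p}{n}\right)$.

\begin{lem}\label{good}
\begin{enumerate}
\item A good prime satisfies $\varepsilon(\ell)=1$. Conversely, a prime $\ell\equiv 3\pmod 4$ with $\varepsilon(\ell)=1$ is good.
\item A product $d$ of good primes divides $p^u+1$ for some $u\geq 1$.
\item For $3\leq w\leq z$, we have
\[
\sum_{\substack{w<\ell\leq z\\ \ell\ \textnormal{good}}}\frac1\ell\geq\frac5{16}\log\frac{\log z}{\log w}-O(1).
\]
The same holds with $1/4$ in place of $5/16$ if the sum is restricted to $\ell\equiv 3\pmod 4$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $p^u\equiv-1$ with $u$ odd, then $-p\equiv p^{u+1}$ is a square. Conversely, if $\ell\equiv 3\pmod 4$ and $\varepsilon(\ell)=1$, then $p$ is a nonresidue modulo $\ell$, and we take $u=(\ell-1)/2$.

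(2) For each $\ell\mid d$, choose an odd $u_\ell$ with $p^{u_\ell}\equiv-1\pmod\ell$. Then $p^{u_\ell\ell^{j-1}}\equiv-1\pmod{\ell^j}$ for all $j\geq 1$. So we can take $u=d\prod u_\ell$.

(3) By (1), the good primes $\ell\equiv 3\pmod 4$ fill a quarter of the reduced classes modulo $4p$. The field $K=\bQ(\zeta_8,p^{1/4})$ is Galois over $\bQ$, and it has degree $16$ because $p$ is unramified in $\bQ(\zeta_8)$. Hence it has an automorphism with $\zeta_8\mapsto\zeta_8^5$ and $p^{1/4}\mapsto-p^{1/4}$. If this is a Frobenius element at $\ell\nmid 2p$, then $\ell\equiv 5\pmod 8$ and $p^{(\ell-1)/4}\equiv-1\pmod\ell$, so $\ell$ is good. These primes have density at least $1/16$. The estimates follow by partial summation from the Chebotarev density theorem with its classical error term.
\end{proof}

Admissibility enters only through the following lemma.

\begin{lem}\label{class}
Let $v\geq 0$, with $v\geq 1$ if $p=3$. There are $b\in\{2p^v,4p^v\}$ and a reduced class $\kappa$ modulo $B=2pb$ such that
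\[
\gcd(\kappa-1,B)=b,\qquad \varepsilon(\kappa)=1,
\]
and $b\mid 2g$ for every admissible $g$ exactly divisible by $p^v$.
\end{lem}

\begin{proof}
Suppose $p\equiv 3\pmod 4$, so that $\varepsilon(n)=\left(\frac np\right)$ for odd $n$. Take $b=2p^v$ and $\kappa\equiv 3\pmod 4$. Modulo $p^{v+1}$, take $\kappa\equiv 1+p^v$ if $v\geq 1$, and $\kappa\equiv 4$ if $v=0$.

Suppose $p\equiv 1\pmod 4$, so that $\varepsilon(n)=\left(\frac{-1}n\right)\left(\frac np\right)$. If $v=0$, take $b=2$, and let $\kappa\equiv 3\pmod 4$ be a nonresidue modulo $p$. If $v\geq 1$, then $g$ is even. Take $b=4p^v$, $\kappa\equiv 5\pmod 8$ and $\kappa\equiv 1+p^v\pmod{p^{v+1}}$.
\end{proof}

\section{The proof of Proposition~\ref{curve}}\label{proof of curve}
Put $n=de$. Then $n$ is prime to $p$ and $\gcd(n,q-1)=e$. Since $x(1-x)^{q-1}$ has a simple zero, the equation defines a geometrically connected curve $C$, which is a tame covering of degree $n$ of the $x$-line. The covering is unramified outside $0,1,\infty$. There is one geometric point above $0$ and one above $\infty$, and there are $e$ above $1$. The Riemann--Hurwitz formula gives
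\[
2g(C)-2=-2n+2(n-1)+(n-e),
\]
so $2g(C)=n-e=e(d-1)$.

Let $Q\equiv 1\pmod n$ be a power of $p$. For a character $\chi$ of $\bF_Q^\times$, let $G(\chi)$ be its Gauss sum with respect to $x\mapsto\exp(2\pi i\operatorname{Tr}_{\bF_Q/\bF_p}(x)/p)$. The trace is invariant under $x\mapsto x^p$, so $G(\chi^p)=G(\chi)$.

The number of points in $C(\bF_Q)$ with $x\neq 0,1,\infty$ is
\[
\sum_{\chi^n=1}\ \sum_{x\neq 0,1}\chi(x)\chi^{q-1}(1-x).
\]
The trivial character contributes $Q-2$. Each of the $e-1$ other characters with $\chi^{q-1}=1$ contributes $-1$. Each of the remaining $n-e$ characters contributes the Jacobi sum
\[
\frac{G(\chi)G(\chi^{q-1})}{G(\chi^q)}=G(\chi^{q-1}).
\]
The points above $0$ and $\infty$ are rational. So are those above $1$, because they are distinguished by the values of the function $y^d/(1-x)^{(q-1)/e}$, whose $e$-th power is $x$. Therefore
\[
\#C(\bF_Q)=Q+1+\sum_{\chi^n=1,\ \chi^{q-1}\neq 1}G(\chi^{q-1}).
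\]
The same formula holds over every finite extension of $\bF_Q$. By the Hasse--Davenport relation, the Frobenius eigenvalues of $C$ over $\bF_Q$ are the numbers $-G(\eta)$ with $\eta=\chi^{q-1}\neq 1$.

Since $n$ divides $d(q-1)$, we have $\eta^d=1$. Hence $\eta^{p^u}=\eta^{-1}$ and $\eta(-1)=1$. It follows that
\[
G(\eta)^2=G(\eta)G(\eta^{-1})=Q.
\]
So every eigenvalue is $\pm\sqrt Q$, and $C$ is supersingular. \qed

\begin{exam}
Take $p=q=7$, $d=11$ and $e=3$. As $11$ divides $7^5+1$, the curve $y^{33}=x(1-x)^6$ is supersingular of genus $15$. No power of $7$ is congruent to $-1$ modulo $33$.
\end{exam}

\section{The proof of Proposition~\ref{divisor}}\label{proof of divisor}
Throughout this section, $X$ is large in terms of $p$. Put
\[
L=\log X,\qquad w=\exp(L^{0.001}),\qquad W=\exp(L^{0.999}),
\]
and $\theta=\min\{1/100,1/(10s_0)\}$, where $s_0$ is as in Theorem~\ref{lower sieve}. Let $\cQ$ be the set of good primes greater than $w$, and $\cD$ the set of positive integers all of whose prime factors lie in $\cQ$.

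We fix $v$ as in Lemma~\ref{class} with $p^v\leq L$, together with the corresponding $b$, $B$ and $\kappa$. Thus $b\leq 4L$. All estimates below are uniform in $v$.

We look for $d$ in the form $1+bam$. The factor $a$ will belong to the set $\cA$ of squarefree products of at most $2\log L$ primes from $(w,W]$. For $a\in\cA$, we have
\begin{equation}\label{small a}
\log(Ba)\leq 3L^{0.999}\log L,\qquad \sum_{r\mid Ba}\frac1r\ll 1.
\end{equation}
The factor $m$ depends on a parameter $z$ with
\begin{equation}\label{range}
L^{0.9993}\leq\log z\leq L^{0.9996}.
\end{equation}
It will belong to the set $\cM_z$ of integers in $(z,z^2]$ with no prime factor at most $z^\theta$. We put
\[
\delta(z)=\frac1{\log z}\exp\Bigl(\sum_{\ell\in\cQ,\ \ell\leq z}\frac1\ell\Bigr).
\]
By Lemma~\ref{good}~(3),
\begin{equation}\label{density}
\delta(z)\gg(\log z)^{-11/16}(\log w)^{-5/16}\geq L^{-0.688}.
\end{equation}

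We call $a\in\cA$ \emph{regular} if
\[
\sum_{s\leq x^{1/10}}E(x;Bas)\leq\frac{x}{aL^4}
\]
for every power $x$ of $2$ with $L^{0.9993}\leq\log x\leq L$.

\begin{lem}\label{irregular}
The sum of $1/a$ over those $a\in\cA$ that are not regular is $O(1/L)$.
\end{lem}

\begin{proof}
By~\eqref{small a}, the moduli $Bas$ are at most $x^{1/3}$. A modulus $n$ arises from at most $\tau(n)$ pairs $(a,s)$. So the sum is at most
\[
\sum_x\frac{L^4}{x}\sum_{n\leq x^{1/3}}\tau(n)E(x;n).
\]
There are $O(L)$ values of $x$, and Theorem~\ref{primes}~(2) with $A=7$ gives the bound.
\end{proof}

The next two lemmas provide a first and a second moment.

\begin{lem}\label{first}
If $a\in\cA$ is regular and $z$ satisfies~\eqref{range}, then
\[
\sum_{\substack{m\in\cM_z\\ 1+bam\in\cD}}\frac1m\gg\delta(z).
\]
\end{lem}

\begin{proof}
We count those $m$ for which $1+bam=h\ell$, with $h$ small and $\ell$ a large prime.

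Let $\cQ'$ be the set of primes in $\cQ$ that are at most $z^\theta$ and do not divide $a$. Let $\mathcal H$ be the set of squarefree products $h$ of primes in $\cQ'$ such that $h\leq z^{1/10}$ and $h\equiv-\kappa\pmod 4$. We claim that
\begin{equation}\label{h sum}
\sum_{h\in\mathcal H}\frac1h\geq\frac14\prod_{r\in\cQ'}\Bigl(1+\frac1r\Bigr)\gg\delta(z)\log z.
\end{equation}
Give the set of all squarefree products of primes in $\cQ'$ the probability measure proportional to $1/h$. The mean of $\log h$ is at most $\sum_{r\leq z^\theta}(\log r)/r\leq\theta\log z+O(1)$. So $h>z^{1/10}$ has probability at most $1/8$. The mean of $(-1)^{(h-1)/2}$ is the product of $(r-1)/(r+1)$ over the primes $r\equiv 3\pmod 4$ in $\cQ'$. This is $o(1)$ by Lemma~\ref{good}~(3) and~\eqref{small a}, so $h\equiv-\kappa\pmod 4$ has probability $1/2+o(1)$. This proves the first inequality in~\eqref{h sum}. The second holds because the primes that divide $a$ or lie in $(z^\theta,z]$ have bounded reciprocal sum.

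Fix $h\in\mathcal H$ and a power $x$ of $2$ in $[z^{1.2},z^{1.5}]$. Consider the primes $\ell\in(x,2x]$ with
\[
h\ell\equiv\kappa\pmod B,\qquad h\ell\equiv 1\pmod a,
\]
and the corresponding integers $m=(h\ell-1)/(ba)$. Since $4p\mid B$, we have $\ell\equiv 3\pmod 4$ and $\varepsilon(\ell)=\varepsilon(\kappa)\varepsilon(h)=1$. Thus $\ell$ is good by Lemma~\ref{good}~(1), and $1+bam=h\ell\in\cD$. By~\eqref{small a}, we have $z<m\leq 2xh/(ba)\leq z^2$. Moreover, $m$ is prime to $h$, and it is prime to $2p$ because $\gcd(\kappa-1,2pb)=b$.

Let $\cP$ be the set of primes $r\leq z^\theta$ not dividing $2ph$. For a squarefree product $s$ of primes in $\cP$, we have $s\mid m$ if and only if $h\ell\equiv 1\pmod{as}$. So the terms divisible by $s$ correspond to the primes $\ell\in(x,2x]$ in one reduced class modulo $Bas$. We apply Theorem~\ref{lower sieve} with $D=z^{1/10}$ and $H=\Delta(x)/\varphi(Ba)$, taking $\gamma(r)=1/r$ if $r\mid a$ and $\gamma(r)=1/(r-1)$ otherwise. Then $|R_s|\leq E(x;Bas)$. The main term is $\gg x/(ba\log^2z)$, and $x/(ba\log^2z)\geq x/(4aL^3)$. The error is at most $x/(aL^4)$ because $a$ is regular. Hence $\gg x/(ba\log^2z)$ of our integers $m$ lie in $\cM_z$, and the sum of their reciprocals is $\gg 1/(h\log^2z)$.

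Different pairs $(h,\ell)$ give different $m$, since $\ell$ is the largest prime factor of $1+bam$. We conclude by summing over the $\gg\log z$ values of $x$, and then over $h$ using~\eqref{h sum}.
\end{proof}

For a nonzero integer $n$, put $\fS(n)=\prod_{r\mid n}(1+1/r)$.

\begin{lem}\label{second}
If $a,a'\in\cA$ are distinct and $z$ satisfies~\eqref{range}, then
\[
\sum_{\substack{m\in\cM_z\\ 1+bam,\ 1+ba'm\in\cD}}\frac1m\ll\delta(z)^2\,\fS(a-a').
\]
\end{lem}

\begin{proof}
For a prime $5\leq r\leq z^\theta$, define a set of classes modulo $r$ by
\[
\Omega_r=
\begin{cases}
\{0\}&\text{if $r\in\cQ$ or $r\mid baa'$,}\\
\{0,-(ba)^{-1},-(ba')^{-1}\}&\text{otherwise.}
\end{cases}
\]
Every $m$ in the sum avoids these classes. In the second case, $\Omega_r$ has two elements if $r\mid a-a'$, and three otherwise. By~\eqref{small a} and Mertens' theorem,
\[
\sum_r\frac{|\Omega_r|}r\geq 3\log\log z-2\sum_{r\in\cQ,\ r\leq z}\frac1r-\sum_{r\mid a-a'}\frac1r-O(1).
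\]
By Theorem~\ref{upper sieve}, an interval $(Y,2Y]$ with $Y\geq z$ contributes $\ll\delta(z)^2\fS(a-a')/\log z$ to the sum. The range $(z,z^2]$ is covered by $O(\log z)$ such intervals.
\end{proof}

We now work with the random variables $\xi_r$ of Theorem~\ref{model}. Put
\[
R=\prod_{w<r\leq W}r^{\xi_r},\qquad m_z=\prod_{z^\theta<r\leq z^2}r^{\xi_r}.
\]
Note that $z^\theta>W$ if $z$ satisfies~\eqref{range}, so that $R$ and $m_z$ are independent.

\begin{lem}\label{typical}
There are absolute constants $c_1,C_1>0$ such that, with probability $1-O(L^{-c_1})$, the integer $R$ has the following properties.
\begin{enumerate}
\item We have $\tau(R)\geq L^{0.69}$.
\item Every divisor of $R$ lies in $\cA$ and is regular.
\item The sum of $\fS(a-a')$ over the ordered pairs of distinct divisors $a,a'$ of $R$ is at most $C_1\tau(R)^2$.
\end{enumerate}
\end{lem}

\begin{proof}
The variable $\omega(R)$ is a sum of independent indicator variables, and its mean is $0.998\log L+O(1)$. By Chernoff's inequality,
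\[
0.996\log L\leq\omega(R)\leq 2\log L
\]
outside an event whose probability is bounded by a negative power of $L$. The lower bound gives (1), since $0.996\log 2>0.69$. The upper bound shows that all divisors of $R$ lie in $\cA$. A given $a\in\cA$ divides $R$ with probability $1/a$, so (2) follows from Lemma~\ref{irregular}.

For (3), we first show that
\begin{equation}\label{singular}
\fS(n)\ll\sum_{s\mid n,\ s\leq L^3}\frac1s\qquad(0<|n|\leq X).
\end{equation}
At most $L$ prime factors of $n$ exceed $L$, so they contribute a bounded factor to $\fS(n)$. If $n_0$ is the product of the other primes dividing $n$, then $\fS(n_0)=\sum_{s\mid n_0}1/s$. For the probability measure proportional to $1/s$ on the divisors of $n_0$, the mean of $\log s$ is at most $\log L+O(1)$. So the terms with $s\leq L^3$ make up at least half of $\fS(n_0)$. This proves~\eqref{singular}.

Assume (2). Then~\eqref{singular} applies to each difference $a-a'$. Every $s\leq L^3$ is prime to $R$, so the orthogonality of characters bounds the sum in (3) by a constant times
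\[
\sum_{s\leq L^3}\frac1{s\varphi(s)}\sum_{\psi\bmod s}\Bigl|\sum_{a\mid R}\psi(a)\Bigr|^2
=\tau(R)^2\sum_{s\leq L^3}\frac1{s\varphi(s)}\sum_{\psi\bmod s}P_\psi(R),
\]
where
\[
P_\psi(R)=\prod_{r\mid R}\frac{1+\operatorname{Re}\psi(r)}2\geq 0.
\]
The principal characters contribute $O(\tau(R)^2)$. If $\psi$ is nonprincipal, its modulus is at most $(\log w)^{3000}$. Then Theorem~\ref{primes}~(1) and partial summation give $\sum_{w<r\leq W}\psi(r)/r=O(1)$. Hence the unconditional mean of $P_\psi(R)$ is
\[
\prod_{w<r\leq W}\Bigl(1-\frac{1-\operatorname{Re}\psi(r)}{2r}\Bigr)\ll L^{-0.499}.
\]
By Markov's inequality, the nonprincipal characters contribute at most $\tau(R)^2$ outside an event of probability $O(L^{-0.499}\log L)$.
\end{proof}

\begin{lem}\label{trial}
There is a constant $c_2=c_2(p)>0$ with the following property. Fix a value of $R$ satisfying \textnormal{(1)--(3)} of Lemma~\ref{typical}, and let $z$ satisfy~\eqref{range}. Then, with probability at least $c_2$, we have $1+bam_z\in\cD$ for some $a\mid R$.
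\end{lem}

\begin{proof}
For $m\in\cM_z$, let $F(m)$ be the number of divisors $a$ of $R$ with $1+bam\in\cD$. By Lemmas~\ref{first} and~\ref{second},
\begin{align*}
S_1&=\sum_{m\in\cM_z}\frac{F(m)}m\gg\tau(R)\delta(z),\\
S_2&=\sum_{m\in\cM_z}\frac{F(m)(F(m)-1)}m\ll\tau(R)^2\delta(z)^2.
\end{align*}
By~\eqref{density}, we have $\tau(R)\delta(z)\gg L^{0.002}$. So the Cauchy--Schwarz inequality gives
\[
\sum_{m\in\cM_z,\ F(m)>0}\frac1m\geq\frac{S_1^2}{S_1+S_2}\gg 1.
\]
The integers $m\in\cM_z$ that are not squarefree contribute only $O(z^{-\theta}\log z)$ to the left side. For squarefree $m\in\cM_z$, the probability that $m_z=m$ is
\[
\prod_{z^\theta<r\leq z^2}\Bigl(1-\frac1r\Bigr)\prod_{r\mid m}\frac1{r-1}\gg\frac1m.
\]
The lemma follows by summing over the squarefree $m$ with $F(m)>0$.
\end{proof}

It remains to repeat this trial. Put
\[
z_1=\exp(L^{0.9993}),\qquad z_{j+1}=z_j^{2/\theta},\qquad J=\Bigl\lfloor\frac{0.0003\log L}{\log(2/\theta)}\Bigr\rfloor.
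\]
Then $z_1,\dots,z_J$ satisfy~\eqref{range}. The intervals $(w,W]$ and $(z_j^\theta,z_j^2]$ are pairwise disjoint, so $R,m_{z_1},\dots,m_{z_J}$ are independent. By Lemmas~\ref{typical} and~\ref{trial}, the probability that $1+bam_{z_j}\notin\cD$ for all $a\mid R$ and all $j\leq J$ is
\[
\ll L^{-c_1}+(1-c_2)^J\ll L^{-c}
\]
for some $c=c(p)\in(0,1)$.

This event depends only on the $\xi_r$ with $r\leq Z=\exp(2L^{0.9996})$. We apply Theorem~\ref{model} with $N=X/p^v\geq X/L$. Then $U\gg L^{0.0004}$, and the error is $O(1/L)$. Hence all but $O(Xp^{-v}L^{-c})$ integers $n\leq X/p^v$ have a divisor $am$ that is prime to $2p$ and satisfies $1+bam\in\cD$.

Suppose that $n$ has such a divisor, that $p\nmid n$, and that $g=p^vn$ is admissible. Put $d=1+bam$. Then $d-1$ divides $2g$ by Lemma~\ref{class}, and $e=2g/(d-1)$ is prime to $p$ because $p^v\mid b$. So $g$ has the required form. The exceptions for the various $v$ add up to $O(XL^{-c})$, and at most $X/L$ integers $g\leq X$ are divisible by a power of $p$ greater than $L$. This proves Proposition~\ref{divisor}. \qed

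\section{The proof of Theorem~\ref{main}}\label{proof of main}
We keep the notation $L$ and $w$ of Section~\ref{proof of divisor}. To apply Proposition~\ref{curve} to a factorization $2g=e(d-1)$, we need a power $q$ of $p$ such that $q-1$ is divisible by $e$ and prime to $d$. The following lemma shows that $q=p^{\varphi(e)}$ almost always works.

\begin{lem}\label{order}
There are only $O(X/L)$ integers $g\leq X$ with a factorization $2g=e(d-1)$ in which $d$ has a prime factor $\ell>w$ dividing $p^{\varphi(e)}-1$.
\end{lem}

\begin{proof}
For such a factorization, $\ord_\ell(p)$ divides both $\ell-1$ and $\varphi(e)$. Write $d=\ell h$, and note that $d\leq 3X$. Put $T=L^4$. We distinguish two cases.

First, suppose that $\ord_\ell(p)$ has a prime factor $t>T$. Then $\ell\equiv 1\pmod t$. Also, $e$ has a divisor $k$ that is either $t^2$ or a prime congruent to $1$ modulo $t$. Since $(\ell h-1)k$ divides $2g$, the number of such $g$ is
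\[
\ll X\sum_{t>T}\Bigl(\sum_\ell\frac1\ell\Bigr)\Bigl(\sum_h\frac1h\Bigr)\Bigl(\sum_k\frac1k\Bigr)
\ll X\sum_{t>T}\frac Lt\cdot L\cdot\frac Lt\ll\frac XL.
\]

Next, let $\mathcal B$ be the set of primes $\ell>w$ such that $\ord_\ell(p)$ has no prime factor greater than $T$. We bound the number of elements of $\mathcal B$ in $(x,2x]$ for $x\geq w$. Since $p^k-1$ has $O(k)$ prime factors, there are $O(x^{2/3})$ primes with $\ord_\ell(p)\leq x^{1/3}$. For each of the others, $\ell-1$ has a divisor $k>x^{1/3}$ with no prime factor greater than $T$. With $\sigma=1/\log T$, their number is at most
\[
\sum_k\frac{2x}k\leq 2x^{1-\sigma/3}\prod_{t\leq T}\bigl(1-t^{\sigma-1}\bigr)^{-1}\ll x^{1-\sigma/3}(\log T)^3,
\]
where we used $t^\sigma<3$. Summing over $x=2^iw$ for $i\geq 0$, we obtain
\[
\sum_{\ell\in\mathcal B}\frac1\ell\ll w^{-\sigma/3}(\log T)^4\ll L^{-2}.
\]
Hence the number of $g\leq X$ such that $2g$ is divisible by some $\ell h-1$ with $\ell\in\mathcal B$ is $\ll XL\sum_{\ell\in\mathcal B}1/\ell\ll X/L$.
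\end{proof}

Now let $g\leq X$ be admissible and outside the exceptional sets of Proposition~\ref{divisor} and Lemma~\ref{order}. Write $2g=e(d-1)$ as in Proposition~\ref{divisor}. Then $d>1$ is a product of good primes greater than $w$. In particular it is odd, and it divides some $p^u+1$ by Lemma~\ref{good}~(2). Put $q=p^{\varphi(e)}$. Since $p\nmid e$, we have $e\mid q-1$. By the choice of $g$, the integer $q-1$ is prime to $d$. So Proposition~\ref{curve} gives a supersingular curve over $\bF_p$ of genus $e(d-1)/2=g$.

The last assertions of Theorem~\ref{main} follow because the admissible integers have density $1$, $1-1/(2p)$ and $1/3$ in the three cases. \qed

\begin{rem}\label{limits}
If $p\equiv 1\pmod 4$, no odd multiple of $p$ is the genus of a curve in Proposition~\ref{curve}. Indeed, suppose $e(d-1)/2$ is odd. Then $d\equiv 3\pmod 4$, so $-1$ is not a square modulo $d$ and $u$ is odd. Hence $\varepsilon(d)=1$, which gives $\left(\frac dp\right)=-1$. So $p$ divides neither $d-1$ nor $e$. These genera require other curves.

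If $p=3$, every good prime is congruent to $1$ modulo $3$. So a genus prime to $3$ can only come from a divisor $d$ of $3^u+1$ with $u$ even, and our argument does not cover these.
\end{rem}

\begin{thebibliography}{KHS20}

\bibitem[Aok08]{Aoki}
N.~Aoki, \emph{On supersingular cyclic quotients of Fermat curves}, Comment. Math. Univ. St. Pauli \textbf{57} (2008).

\bibitem[Erd65]{Erdos}
P.~Erd\H{o}s, \emph{On the distribution of divisors of integers in the residue classes (mod $d$)}, Bull. Soc. Math. Gr\`ece \textbf{6} (1965).

\bibitem[GSX00]{GSX}
A.~Garcia, H.~Stichtenoth, and C.-P.~Xing, \emph{On subfields of the Hermitian function field}, Compositio Math. \textbf{120} (2000).

\bibitem[GV95]{GV}
G.~van der Geer and M.~van der Vlugt, \emph{On the existence of supersingular curves of given genus}, J. Reine Angew. Math. \textbf{458} (1995).

\bibitem[HR74]{HR}
H.~Halberstam and H.-E.~Richert, \emph{Sieve methods}, Academic Press, 1974.

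\bibitem[HT88]{HT}
R.~R.~Hall and G.~Tenenbaum, \emph{Divisors}, Cambridge Tracts in Math. \textbf{90}, Cambridge University Press, 1988.

\bibitem[IK04]{IK}
H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

\bibitem[KP19]{KP}
V.~Karemaker and R.~Pries, \emph{Fully maximal and fully minimal abelian varieties}, J. Pure Appl. Algebra \textbf{223} (2019).

\bibitem[KHS20]{KHS}
M.~Kudo, S.~Harashita, and H.~Senda, \emph{The existence of supersingular curves of genus $4$ in arbitrary characteristic}, Res. Number Theory \textbf{6} (2020).

\bibitem[MT84]{MT}
H.~Maier and G.~Tenenbaum, \emph{On the set of divisors of an integer}, Invent. Math. \textbf{76} (1984).

\bibitem[Oor05]{Oort}
F.~Oort, \emph{Abelian varieties isogenous to a Jacobian}, in: Problems from the Workshop on Automorphisms of Curves, Rend. Sem. Mat. Univ. Padova \textbf{113} (2005).

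\bibitem[Pri19]{Pries}
R.~Pries, \emph{Current results on Newton polygons of curves}, in: Open problems in arithmetic algebraic geometry, International Press, 2019.

\bibitem[Ten99]{Tenenbaum}
G.~Tenenbaum, \emph{Crible d'\'Eratosth\`ene et mod\`ele de Kubilius}, in: Number theory in progress, Vol.~2, de Gruyter, 1999.

\end{thebibliography}

\end{document}
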